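\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{GJ}{Greene--Jabuka obstruction}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\X}{\mathcal{X}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rk}{rk}

\title{The slice-ribbon conjecture for odd pretzel knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
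We prove the slice-ribbon conjecture for pretzel knots and links with any number of strands whose parameters are odd and different from $\pm1$. Donaldson's theorem and correction terms are used to decide when the branched double cover of such a knot of signature zero bounds a smooth rational homology ball. This leaves the mutants of ribbon knots, which we handle by a mod $2$ count of $U(3)$ representations. The count is finite-dimensional and also applies to locally flat discs.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, manifolds are oriented, and they are smooth unless we call them topological. A link in $S^3$ is \emph{slice} if its components bound disjoint smooth discs in $B^4$, and \emph{topologically slice} if they bound disjoint locally flat discs. Casson's problem \cite[Problem 4.5]{Kirby} is to decide which rational homology 3-spheres are boundaries of rational homology 4-balls. Much of the work on it has been driven by Fox's conjecture that slice knots are ribbon \cite[Problem 1.33]{Kirby}, because the double cover of $B^4$ branched over a slice disc is such a ball.

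Lisca \cite{Lisca} solved both problems for lens spaces and 2-bridge knots. Greene and Jabuka \cite{GJ} proved the conjecture for three-stranded pretzel knots with odd parameters, and Lecuona \cite{Lec12} proved it for a family of Montesinos knots with three tangles. Choe and Park \cite{CP} settled both problems for spherical 3-manifolds and the corresponding Montesinos knots. They ended by asking about other Seifert manifolds with three singular fibers.

Two further difficulties appear when there are more fibers. The first is that the lattice embedding problem grows with their number. The second is that the branched double cover forgets the order of the tangles, although sliceness depends on it. For instance, $P(3,-3,5,-5,7)$ is ribbon, while Herald, Kirk and Livingston \cite{HKL} showed by a computation of twisted Alexander polynomials that its mutant $P(3,5,-3,-5,7)$ is not slice. The general results on pretzel knots with many strands have therefore concluded only that a slice knot has a ribbon \emph{mutant}. Lecuona \cite{Lec15} proved a result of this kind when one parameter is even, outside an exceptional family, and Bryant \cite{Bryant} proved one for five odd parameters; see also Long \cite{Long}. For two-component pretzel links with four strands, Aceto, Kim, Park and Ray \cite{AKPR} overcame the mutation problem by using triple branched covers.

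We resolve both difficulties for odd parameters and any number of strands. Recall that if $p_1,\dots,p_n$ are odd, then $P(p_1,\dots,p_n)$ is a knot for odd $n$ and a two-component link for even $n$.

\begin{theorem}\label{thm:main}
Let $p_1,\dots,p_n$ be odd integers with $|p_i|\geq3$. The following are equivalent.
\begin{enumerate}
\item $P(p_1,\dots,p_n)$ is slice.
\item $P(p_1,\dots,p_n)$ is ribbon.
\item The cyclic sequence $(p_1,\dots,p_n)$ can be reduced to length at most one by repeatedly deleting two adjacent entries whose sum is zero.
\end{enumerate}
\end{theorem}

The first half of the proof answers Casson's problem for a family of Seifert manifolds with arbitrarily many singular fibers. Up to orientation, the family contains the branched double covers of all the knots of signature zero in Theorem \ref{thm:main}. Our notation for Seifert manifolds is that of \cite{CP} and is recalled in Section \ref{sec:prelim}.

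\begin{theorem}\label{thm:balls}
Let $a_1,\dots,a_k,q_1,\dots,q_l\geq3$ be odd integers with $k>l$ and $\sum1/a_i>\sum1/q_j$. Then
\[
Y\bigl(k;(a_1,a_1-1),\dots,(a_k,a_k-1),(q_1,1),\dots,(q_l,1)\bigr)
\]
bounds a smooth rational homology ball if and only if $k=l+1$ and, after reindexing, $q_j=a_j$ for $j=1,\dots,l$.
\end{theorem}

The second half is an obstruction that sees the order of the tangles. It applies to more general Montesinos knots and does not need a smooth structure.

\begin{theorem}\label{thm:top}
Let $K=M(b;(\alpha_1,\beta_1),\dots,(\alpha_n,\beta_n))$ be a Montesinos knot with all $\alpha_i\geq3$ odd. Suppose there are indices $i<j<i'<j'$ such that $\{i,i'\}$ and $\{j,j'\}$ are complementary pairs, and that $\alpha_i$ and $\alpha_j$ are prime to each other and to the remaining $n-4$ multiplicities. Then $K$ is not topologically slice.
\end{theorem}

\begin{corollary}\label{cor:count}
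Let $a_0,\dots,a_g\geq3$ be pairwise coprime odd integers. Consider the knots $P(a_0,p_1,\dots,p_{2g})$, where $(p_1,\dots,p_{2g})$ runs over the orderings of $\pm a_1,\dots,\pm a_g$. They all have the same branched double cover. The proportion of orderings that give ribbon knots is $2^g/(g+1)!$, and the other orderings give knots that are not topologically slice.
\end{corollary}

Here is an outline of the argument. Greene and Jabuka combined Donaldson's theorem with correction terms to obtain a covering condition on a lattice embedding. Their work and Bryant's exploit this condition by counting cosets. We observe instead that Bessel's inequality forces a normal vector to the embedded sublattice to have nonnegative coordinates, after which two explicit families of test points determine the embedding. A related inequality for Seifert lattices is used by Issa and McCoy \cite{IM}. The outcome is that a slice disc selects a matching of opposite parameters.

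It remains to show that no two matched pairs cross. Let $W$ be the double cover of $B^4$ branched over the disc. We prove that arbitrary unitary matrices of the appropriate finite orders, one for each matched pair, are realized by a representation of $\pi_1(W)$. The lift of the knot bounds a disc in $W$, and this imposes a relation on the matrices. For two crossing pairs, a suitable choice in $U(3)$ violates the relation.

The representations are produced by a degree argument in the spirit of Gerstenhaber and Rothaus \cite{GR}. It is a finite-dimensional version, for flat connections, of Fintushel and Stern's count of reducible instantons on orbifolds \cite{FS}. The device of keeping half of a system of equations that is isotropic for a quadratic form comes from the work of Borisov and Joyce \cite{BJ} and Oh and Thomas \cite{OT} on Calabi--Yau fourfolds. In the smooth category, Daemi and Scaduto \cite{DS} and Imori \cite{Imori} used instantons to extend $SU(2)$ representations of torus knot groups over concordances.

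\begin{remark}
We do not treat even parameters or parameters $\pm1$, and we do not determine concordance orders. Condition (3) would have to change if $\pm1$ were allowed, since the stevedore knot $P(1,1,-5)$ is ribbon. The question of Choe and Park for arbitrary Seifert manifolds with three singular fibers is not answered here.
\end{remark}

\subsection*{Organization}
Section \ref{sec:prelim} describes Montesinos knots and their branched covers, and Section \ref{sec:obstruction} recalls the smooth obstruction. Theorem \ref{thm:balls} is proved in Section \ref{sec:balls}. Section \ref{sec:reps}, which can be read independently, constructs the unitary representations. The results on knots are proved in Section \ref{sec:knots}.

\section{Pretzel knots as Montesinos knots}\label{sec:prelim}

\subsection{Seifert manifolds and their characters}
Let $Y=Y(b;(\alpha_1,\beta_1),\dots,(\alpha_n,\beta_n))$, with $\alpha_i>\beta_i>0$ coprime, be the boundary of the following star-shaped plumbing. The central vertex has weight $-b$, and the weights on the $i$-th leg are the negatives of the entries in the Hirzebruch--Jung continued fraction of $\alpha_i/\beta_i$. Put $e(Y)=b-\sum\beta_i/\alpha_i$. The plumbing is negative definite if $e(Y)>0$, and $|H_1(Y)|=\alpha_1\cdots\alpha_n|e(Y)|$ if $e(Y)\neq0$.

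Arrange the cone points of the base $S^2$ along the equator in the order $1,\dots,n$. If $f$ is a regular fiber, then $\pi_1(Y)/\langle f\rangle$ is the orbifold group
\[
\Delta=\langle x_1,\dots,x_n\mid x_1^{\alpha_1},\dots,x_n^{\alpha_n},\ x_1\cdots x_n\rangle .
\]
Here $x_i$ is a small loop around the $i$-th cone point, joined to a base point through the northern hemisphere. It is oriented so that the southern push-off of the equator represents $x_1\cdots x_n$.

A \emph{character} is a homomorphism to $U(1)$. The pair $\{i,i'\}$ is \emph{complementary} if $\beta_i/\alpha_i+\beta_{i'}/\alpha_{i'}=1$, in which case $\alpha_i=\alpha_{i'}$. For such a pair, let $\X_{ii'}$ be the group of characters of $\Delta$ that are trivial on all generators except $x_i$ and $x_{i'}$. It is cyclic of order $\alpha_i$, and its elements satisfy $\psi(x_{i'})=\psi(x_i)^{-1}$. We regard them as characters of $H_1(Y)$.

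If $Y$ bounds a topological rational homology ball $W$, let $\X(W)$ be the group of characters of $H_1(Y)$ that extend over $W$. It is the annihilator of $\ker(H_1(Y)\to H_1(W))$, and its order is $|H_1(Y)|^{1/2}$ \cite[Lemma 3]{CG}.

\subsection{Montesinos knots}
The manifold $Y$ has an involution that covers the reflection in the equator and reverses the fibers. The quotient is $S^3$. The branch set is the Montesinos link $M(b;(\alpha_1,\beta_1),\dots,(\alpha_n,\beta_n))$, whose tangles appear in the same cyclic order as the cone points \cite[Chapter 12]{BZ}.

\begin{lemma}\label{lem:lift}
Suppose that all $\alpha_i$ are odd and that the branch set is a knot $K$. Put $y_i=x_i^{(\alpha_i+1)/2}$, so that $y_i^2=x_i$. Then the lift $\widetilde K\subset Y$, suitably oriented, represents the conjugacy class of $(y_1\cdots y_n)^2$ in $\Delta$.
\end{lemma}

\begin{proof}
The fixed set $\widetilde K$ meets each regular fiber over the equator in two points. A neighborhood of the $i$-th singular fiber is $(D^2\times S^1)/\Z_{\alpha_i}$, and the involution is induced by complex conjugation in both factors. The fixed set there consists of two arcs, each lying over a diameter of $D^2$. As $\alpha_i$ is odd, the two halves of such a diameter project to opposite sides of the cone point. So $\widetilde K$ is a connected double cover of the equator, and it runs twice along the orbifold loop $\gamma$ that passes straight through every cone point.

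A diameter is homotopic to a half turn in $D^2$, which turns through the angle $\alpha_i\pi$ in the base. Measured in the direction of $x_i$, a detour to the north of the cone point turns through $-\pi$. The difference is $(\alpha_i+1)/2$ full turns. The northern push-off of the equator is null-homotopic, so $\gamma=y_1\cdots y_n$.
\end{proof}

\subsection{Odd pretzel knots}\label{sec:pretzel}
Let $K=P(p_1,\dots,p_n)$ with all $p_i$ odd and $|p_i|\geq3$. Suppose that $k$ parameters are positive and $l$ are negative. Up to a mirror convention, $K$ is the Montesinos link with $b=k$ in which a parameter $a>0$ contributes $(a,a-1)$ and a parameter $-q<0$ contributes $(q,1)$. Thus $e(Y)=\sum1/p_i$, and complementary pairs are pairs of opposite parameters.

Suppose that $n$ is odd, so that $e(Y)\neq0$. The knot has a Seifert surface made of two discs and $n$ twisted bands. Up to sign, its symmetrized Seifert form is the restriction of $\sum p_iz_i^2$ to the hyperplane $\sum z_i=0$. The orthogonal complement of this hyperplane is spanned by $(1/p_1,\dots,1/p_n)$, whose square is $e(Y)$. Hence
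\begin{equation}\label{eq:signature}
\pm\sigma(K)=k-l-\operatorname{sign}e(Y).
\end{equation}

We also use a standard ribbon move (see \cite{Bryant,Lec15}). If $n\geq3$ and two cyclically adjacent parameters have sum zero, one band move turns the link into the split union of an unknot and the pretzel link with those two parameters deleted. Since $P(p)$ is the unknot and $P(p,-p)$ is the two-component unlink, this proves the implication (3)$\Rightarrow$(2) in Theorem \ref{thm:main}.

\section{The obstruction from Donaldson's theorem and correction terms}\label{sec:obstruction}

Let $Y$ be a Seifert manifold with $e(Y)>0$, and let $X$ be its negative definite plumbing. Write $\Lambda$ for $H_2(X)$ with the \emph{negative} of the intersection form, and let $N=\rk\Lambda$. We identify $H_1(Y)$ with $\Lambda^*/\Lambda$, so that the meridians of the vertices form the basis dual to the vertices.

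The following is \cite[Theorem 3.6]{GJ}; lattices with property (a) are called cubiquitous in \cite{GO}. We repeat the short proof because we need to know how the embedding depends on the ball.

\begin{GJ}
Suppose that $Y$ bounds a smooth rational homology ball $W$. Then there is an embedding of $\Lambda$ in the standard lattice $\Z^N$ with the following properties.
\begin{itemize}
\item[(a)] Every coset of $\Lambda$ in $\Z^N$ contains a vector in $\{0,1\}^N$.
\item[(b)] $\X(W)$ consists of the characters $\psi_y(\xi)=\exp(2\pi\sqrt{-1}\,\xi\cdot y)$ with $y\in\Z^N$.
\end{itemize}
\end{GJ}

\begin{proof}
The closed manifold $\widehat X=X\cup-W$ is negative definite. By Donaldson's theorem \cite{Don}, $H_2(\widehat X)/\text{torsion}$ is the standard lattice, and so $\Lambda\subset\Z^N\subset\Lambda^*$. The exact sequence
\[
H_2(\widehat X)\longrightarrow H_2(\widehat X,W)=\Lambda^*\longrightarrow H_1(W)
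\]
shows that $\ker(H_1(Y)\to H_1(W))=\Z^N/\Lambda$. This gives (b).

Every vector $\xi\in\Z^N$ with odd coordinates is, modulo torsion, the Chern class of a spin$^c$ structure on $\widehat X$. Its restriction $\mathfrak t$ to $Y$ extends over $W$, so $d(Y,\mathfrak t)=0$ \cite[Proposition 9.9]{OS1}. Only the central vertex of the plumbing can have valence greater than the absolute value of its weight. Therefore \cite[Corollary 1.5]{OS2} applies, and it gives
\[
4d(Y,\mathfrak t)=N-\min\{|\xi'|^2:\xi'\in\xi+2\Lambda\}.
\]
So $\xi+2\Lambda$ contains a vector in $\{\pm1\}^N$. Substituting $\xi=2x-(1,\dots,1)$ gives (a).
\end{proof}

\section{Seifert manifolds bounding rational homology balls}\label{sec:balls}

\subsection{A covering lemma}
Let $\delta_1,\dots,\delta_k$ be the standard basis of $\Z^k$. Fix integers $a_1,\dots,a_k\geq3$, and give $\Z^k$ the inner product $\langle u,v\rangle=\sum a_iu_iv_i$.

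\begin{lemma}\label{lem:cover}
Let $c_1,\dots,c_{k-1}\in\Z^k$ be pairwise orthogonal vectors, each with coordinate sum $1$ and odd square $q_j=\langle c_j,c_j\rangle$. Let $\mathcal L$ be the subgroup they generate. Suppose that for every $z\in\Z^k$ there are $C\in\mathcal L$ and $m\in\Z$ with
\begin{equation}\label{eq:box}
0\leq z_i-a_iC_i+m\leq a_i\qquad(i=1,\dots,k).
\end{equation}
Then the $c_j$ are distinct standard basis vectors.
\end{lemma}

\begin{proof}
Write $c_{ji}$ for the $i$-th coordinate of $c_j$, and put
\[
\nu_i=1-\sum_j\frac{a_ic_{ji}}{q_j}.
\]
Orthogonality and the condition on coordinate sums give $\sum_i\nu_iC_i=0$ for each $C=c_j$, and hence for all $C\in\mathcal L$. Bessel's inequality for $\delta_i$ reads $\sum_ja_ic_{ji}^2/q_j\leq1$. Since $c\leq c^2$ for every integer $c$, it follows that $\nu_i\geq0$. Moreover, if $\nu_i=0$, then $\delta_i\in\mathcal L\otimes\Q$ and $c_{ji}\in\{0,1\}$ for all $j$.

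Let $I_0$ and $I_+$ be the sets of indices with $\nu_i=0$ and $\nu_i>0$ respectively. As $\mathcal L$ has rank $k-1$, the set $I_+$ is nonempty. If it has one element, then each $c_j$ vanishes there. So $c_j$ has coordinates in $\{0,1\}$ with sum $1$, and the lemma follows.

Suppose, for a contradiction, that $I_+$ contains distinct indices $r$ and $s$. If $C\in\mathcal L$ does not vanish on $I_+$, there are $u,v\in I_+$ with $C_u>0>C_v$. For any such $u$ and $v$, \eqref{eq:box} implies
\begin{equation}\label{eq:slide}
a_uC_u-z_u\ \leq\ m\ \leq\ -z_v-a_v(|C_v|-1).
\end{equation}

First take $z_r=a_r+1$, $z_s=0$, and $z_i=2$ otherwise. The vector $C$ cannot vanish on $I_+$, since that would give both $m\leq-1$ and $m\geq0$. The right side of \eqref{eq:slide} is at most $0$, which forces $u=r$ and $C_r=1$. The left side is then $-1$, which forces $v=s$ and $C_s=-1$. So $C$ agrees with $\delta_r-\delta_s$ on $I_+$, and $\nu_r=\nu_s$. As $r$ and $s$ were arbitrary, $\nu$ is constant on $I_+$. Consequently each $c_j$ has coordinate sum $0$ on $I_+$. It therefore has exactly one nonzero coordinate on $I_0$, and that coordinate is $1$.

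Next let $E\in\Z^{I_0}$. Take $z_r=a_r$ and $z_s=0$, take $z_i=1$ for the other $i\in I_+$, and take $z_i=1+a_iE_i$ for $i\in I_0$. If $C$ vanishes on $I_+$, then $m=0$. Otherwise the left side of \eqref{eq:slide} is at least $0$ and the right side is at most $0$. Equality forces $m=0$, and forces $C$ to agree with $\delta_r-\delta_s$ on $I_+$. In both cases \eqref{eq:box} gives $C_i=E_i$ for $i\in I_0$.

Thus $E$ or $E+\delta_r-\delta_s$ lies in $\mathcal L$ for every $E\in\Z^{I_0}$. It follows that $\mathcal L\cap\Z^{I_0}$ has index at most two in $\Z^{I_0}$, so $2\delta_i\in\mathcal L$ for all $i\in I_0$.

Given $j$, choose $i\in I_0$ with $c_{ji}=1$. The coefficient of $c_j$ in $2\delta_i$ is $2a_i/q_j$, and it is an integer. Since $q_j$ is odd, we get $q_j\leq a_i$, and so $c_j=\delta_i$. Hence $\mathcal L\subset\Z^{I_0}$. This is impossible, because $|I_0|\leq k-2$.
\end{proof}

\subsection{The matching determined by a ball}

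\begin{proposition}\label{prop:matching}
Let $Y$ be as in Theorem \ref{thm:balls}, and suppose that it bounds a smooth rational homology ball $W$. Then $k=l+1$, and all but one of the singular fibers can be partitioned into complementary pairs $\{i,i'\}$ so that $\X(W)=\prod\X_{ii'}$.
\end{proposition}

\begin{proof}
The lattice $\Lambda$ has a central vertex $v_0$ of square $k$, a chain $v_{i,1},\dots,v_{i,a_i-1}$ of vertices of square $2$ for each $i$, and a vertex $u_j$ of square $q_j$ for each $j$. Adjacent vertices have product $-1$. The rank is $N=\sum a_i+l+1-k$. Embed $\Lambda$ in $\Z^N$ as in Section \ref{sec:obstruction}.

We claim that, after changing signs and relabeling the basis of $\Z^N$,
\[
v_{i,t}=e_{i,t+1}-e_{i,t},
\]
where the $e_{i,t}$ with $1\leq t\leq a_i$ are distinct basis vectors. The first two vertices of a chain can always be put in this form. The only other possibility for the third is $e_{i,1}+e_{i,2}$, which is congruent to $v_{i,1}$ modulo $2$. This is excluded because the chain has even length, and its fourth vertex has products of different parities with the first and the third. For the later vertices, and for vertices in other chains, note that a vector of square $2$ which has equal coordinates in three places is zero in those places. The claim follows.

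In particular $\sum a_i\leq N$. Since $k>l$, we get $k=l+1$, and the $e_{i,t}$ form the whole basis. Put $w_i=\sum_te_{i,t}$. The component of $v_0$ in the $i$-th block has the form $e_{i,1}+\lambda w_i$. Its square is at least $1$, with equality only for $\lambda=0$. Hence $v_0=\sum_ie_{i,1}$.

Each $u_j$ is orthogonal to the chains, so $u_j=-\sum_ic_{ji}w_i$ for some integers $c_{ji}$. The products among $v_0,u_1,\dots,u_l$ say that the vectors $c_j=(c_{ji})$ have coordinate sum $1$, are pairwise orthogonal for $\langle\ ,\ \rangle$, and have squares $q_j$.

Summing the coordinates in each block defines a surjection $\Z^N\to\Z^k$. It kills the chains, sends $v_0$ to $(1,\dots,1)$, sends $u_j$ to $-(a_ic_{ji})_i$, and maps $\{0,1\}^N$ into $\prod[0,a_i]$. So property (a) gives \eqref{eq:box}. By Lemma \ref{lem:cover} we may reindex so that $u_j=-w_j$. Then $q_j=a_j$, and we pair the $j$-th chain with $u_j$.

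The vector $y=e_{j,1}$ is a rational combination of $u_j$ and the $j$-th chain, and the coefficient of $u_j$ is $-1/a_j$. So $\psi_y$ is trivial on the meridian of $v_0$, which is the regular fiber, and on the meridians of all vertices in the other legs. Its value on the meridian of $u_j$ has order $a_j$. Therefore $\psi_y$ generates the character group of the $j$-th pair.

By property (b) we now have $\prod\X_{ii'}\subset\X(W)$. Since $e(Y)=1/a_k$, both groups have order $q_1\cdots q_l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:balls}]
Necessity is contained in Proposition \ref{prop:matching}. Conversely, if the condition holds, then up to orientation $Y$ is the branched double cover of the ribbon knot $P(a_1,-a_1,\dots,a_l,-a_l,a_k)$.
\end{proof}

\section{Unitary representations of 4-manifolds with lens space boundary}\label{sec:reps}

In this section $D$ is a compact connected topological 4-manifold with $H_1(D;\Z_2)=0$ and definite intersection form, whose boundary is a nonempty union of lens spaces. We orient it to be negative definite.

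Let $L_1,L_1',\dots,L_m,L_m'$ be distinct boundary components, with an orientation-reversing homeomorphism $L_i\to L_i'$ for each $i$. Choose generators of $\pi_1(L_i)\cong\pi_1(L_i')\cong\Z_{\alpha_i}$ that correspond under this homeomorphism. Join them to a base point to obtain elements $x_i,x_i'\in\pi_1(D)$. A representation of $\pi_1(D)$ is \emph{admissible} if it is trivial on all the other boundary components.

\begin{theorem}\label{thm:extend}
Assume the following.
\begin{itemize}
\item[(i)] Every admissible character satisfies $\psi(x_i')=\psi(x_i)^{-1}$ for all $i$.
\item[(ii)] Whenever $\zeta_i^{\alpha_i}=1$ for all $i$, there is an admissible character with $\psi(x_i)=\zeta_i$ for all $i$.
\end{itemize}
Then for any $X_1,\dots,X_m\in U(r)$ with $X_i^{\alpha_i}=1$, there is a representation $\rho\colon\pi_1(D)\to U(r)$ with $\rho(x_i)=X_i$ for all $i$. It can be chosen so that a path of representations joins it to an admissible diagonal representation.
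\end{theorem}

We will often use the fact that the conjugacy class of a unitary matrix of bounded finite order is constant in a connected family.

\subsection{The index}
Let $G\subset U(r)$ be a block diagonal product of unitary groups. Give its Lie algebra $\g$ the inner product $-\operatorname{tr}(uv)$. For $\rho\colon\pi_1(D)\to G$, put $h^j=\dim H^j(D;\g_\rho)$. A lens space has no cohomology in degrees $1$ and $2$ with such coefficients, so the intersection form on $H^2(D;\g_\rho)$ is nondegenerate. Let $h^+$ and $h^-$ be its positive and negative indices, and define
\[
\ind_G(\rho)=\dim\g-h^0+h^1-h^+ .
\]

For a boundary component $L$, let $\g^L$ be the subspace of $\g$ fixed by $\pi_1(L)$. Duality and the exact sequence of $(D,\partial D)$ give $h^3=h^1-h^0+\sum_L\dim\g^L$. Therefore
\begin{equation}\label{eq:euler}
2h^0-2h^1+h^2=\chi(D)\dim\g+\sum_L\dim\g^L ,
\end{equation}
and this number is a locally constant function of $\rho$.

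\begin{lemma}\label{lem:index}
If $\rho$ is admissible and each $\rho(x_i')$ is conjugate in $G$ to $\rho(x_i)^{-1}$, then $\ind_G(\rho)=\sum_{i=1}^m(\dim\g-\dim\g^{L_i})$.
\end{lemma}

\begin{proof}
An orthogonal transformation is conjugate to its inverse, so the orthogonal local systems on $L_i$ and $L_i'$ are isomorphic. Glue $L_i$ to $L_i'$ for each $i$. Cap off the other boundary components by arbitrary 4-manifolds carrying the trivial local system.

On a closed topological 4-manifold, the signature twisted by an orthogonal local system is the ordinary signature times the rank. For smooth manifolds this follows from the index theorem \cite{AS}. The topological case follows because both sides are bordism invariants over $B\pi$, and the smooth and topological oriented bordism groups of $B\pi$ in dimension four are both rationally $\Q\oplus H_4(\pi;\Q)$. Novikov additivity now gives $h^+-h^-=\sigma(D)\dim\g$.

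If $D$ has $n$ boundary components, then $\chi(D)+\sigma(D)=2-n$. Combining these facts with \eqref{eq:euler}, we get $2\ind_G(\rho)=\sum_L(\dim\g-\dim\g^L)$. The components $L_i$ and $L_i'$ contribute equally, and the others contribute zero.
\end{proof}

\subsection{Curvature on a simplicial complex}
Attach a 4-cell to each boundary component $L$ along its universal covering $S^3\to L$. The resulting space is homotopy equivalent to a finite simplicial complex $\Sigma$, since compact topological manifolds have finite homotopy type \cite{West}. The new cells do not change $\pi_1$ or the cohomology in degrees at most $2$.

Each $L\cup e^4$ is acyclic over $\R$, and it has no cohomology in degrees $1$ and $2$ with coefficients in $\g_\rho$. Hence $H_4(\Sigma;\R)\cong H_4(D,\partial D;\R)$ and $H^2(\Sigma;\g_\rho)\cong H^2(D,\partial D;\g_\rho)$. Choose a real 4-cycle $\sum_\tau z_\tau\tau$ representing the fundamental class. The cup product on $H^2(\Sigma;\g_\rho)$, evaluated on this cycle, is the intersection form of $D$.

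Order the vertices of $\Sigma$ and choose a maximal tree. Let $\mathcal A$ be the compact manifold of assignments $A=(A_{ij})$ of elements of $G$ to the edges $i<j$, with $A_{ij}=1$ on the tree. The group $G$ acts on it by conjugation. Let $C^j$ be the space of $\g$-valued functions on the $j$-simplices, with its natural invariant inner product, and put $c^j=\dim C^j$. Then $\dim\mathcal A=c^1-c^0+\dim\g$.

For $A\in\mathcal A$, define
\begin{align*}
(d_Ax)_{i_0\dots i_{j+1}}&=\Ad(A_{i_0i_1})x_{i_1\dots i_{j+1}}+\sum_{t\geq1}(-1)^tx_{i_0\dots\widehat{i_t}\dots i_{j+1}} &&(x\in C^j),\\
Q_A(x)&=\sum_{\tau=(i_0\dots i_4)}z_\tau\,\bigl\langle x_{i_0i_1i_2},\Ad(A_{i_0i_2})x_{i_2i_3i_4}\bigr\rangle &&(x\in C^2).
\end{align*}
The holonomy around a 2-simplex is $\eta_{ijk}=A_{ij}A_{jk}A_{ik}^{-1}$. We call $A$ \emph{flat} if all $\eta_{ijk}=1$. The flat elements form the compact set $\mathcal R=\Hom(\pi_1(D),G)$. At a flat $A$, the maps $d_A$ are the twisted coboundary maps, and on cocycles $Q_A$ is the intersection form.

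Define the \emph{curvature} $F(A)\in C^2$ by $F(A)_{ijk}=\frac12(\eta_{ijk}-\eta_{ijk}^{-1})$. In a neighborhood of $\mathcal R$ it vanishes exactly on $\mathcal R$. Its derivative at a flat $A$ is $d_A$.

\begin{lemma}\label{lem:isotropic}
For every $\epsilon>0$ there is an invariant neighborhood of $\mathcal R$ in $\mathcal A$ on which
\[
|d_AF(A)|\leq\epsilon|F(A)|\qquad\text{and}\qquad|Q_A(F(A))|\leq\epsilon|F(A)|^2 .
\]
\end{lemma}

\begin{proof}
The set on which one of the inequalities fails is invariant and semialgebraic. Suppose that its closure meets $\mathcal R$. By the curve selection lemma \cite[Proposition 8.1.13]{BCR}, there is a real analytic arc $A(t)$, with $A(0)$ flat, that lies in this set for small $t>0$. Write $F(A(t))=t^\ell x+O(t^{\ell+1})$ with $x\neq0$. We show that $d_{A(0)}x=0$ and $Q_{A(0)}(x)=0$. Letting $t\to0$ then gives a contradiction.

We have $\eta_{ijk}(t)=1+t^\ell x_{ijk}+O(t^{\ell+1})$. Computing $A_{ij}A_{jk}A_{kl}$ in two ways gives
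\[
\eta_{ijk}\,\eta_{ikl}=(A_{ij}\eta_{jkl}A_{ij}^{-1})\,\eta_{ijl},
\]
and so $x$ is a cocycle.

Let $J_\ell=G(\R[t]/(t^\ell))$, the Lie group of $(\ell-1)$-jets of curves in $G$. Modulo $t^\ell$, the arc $A(t)$ is a flat $J_\ell$-connection. Any lift of it to $J_{\ell+1}$, edge by edge, has a holonomy cocycle, and two lifts give cohomologous cocycles. Thus $[x]$ is the usual obstruction class of deformation theory, which we compute with differential forms as in \cite{GM}.

Embed $\Sigma$ linearly in a Euclidean space and let $V$ be an open regular neighborhood. The projection $J_\ell\to G$ splits and has contractible kernel. So the flat $J_\ell$-bundle over $V$ is induced from the $G$-bundle with holonomy $A(0)$, and its flat connection has the form
\[
\nabla(t)=\nabla_0+t\theta_1+\dots+t^{\ell-1}\theta_{\ell-1},
\]
where $\nabla_0$ is the flat connection with holonomy $A(0)$. For real $t$ this formula defines a $G$-connection. Its curvature is a polynomial $\Omega(t)=t^\ell\omega+O(t^{\ell+1})$.

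Modulo $t^{\ell+1}$, parallel transport by $\nabla(t)$ along the edges is a lift of the flat $J_\ell$-connection to $J_{\ell+1}$. The curvature lies in the abelian ideal $t^\ell\g$. By Stokes' theorem, the holonomy cocycle of this lift is given, up to a universal sign, by the integrals of $\omega$ over the 2-simplices. Hence $[\omega]=\pm[x]$.

By Chern--Weil theory, $\operatorname{tr}(\Omega(t)\wedge\Omega(t))$ is exact for every real $t$, because it vanishes at $t=0$. So each of its coefficients is exact. The coefficient of $t^{2\ell}$ is $\operatorname{tr}(\omega\wedge\omega)$. Thus the cup square of $[x]$ is zero in $H^4(\Sigma;\R)$, and $Q_{A(0)}(x)=0$.
\end{proof}

\subsection{A finite-dimensional model}
From now on $G=U(r)$. For $1\leq j\leq r$, let $\iota_j$ be the diagonal matrix with $-1$ in the $j$-th place and $1$ elsewhere. Let $\Gamma_j$ be the group generated by $\iota_1,\dots,\iota_j$, with $\Gamma_0=1$. Its centralizer is $G_j=U(1)^j\times U(r-j)$, with Lie algebra $\g_j$. In particular $G_r$ is the diagonal torus.

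\begin{proposition}\label{prop:model}
There are an invariant open neighborhood $\mathcal U\subset\mathcal A$ of $\mathcal R$, a $G$-vector bundle $O$ over $M=\mathcal U\times C^3$, and a smooth equivariant section $s$ of $O$ with the following properties.
\begin{enumerate}
\item The zero set of $s$ is $\mathcal R\times\{0\}$.
\item At a zero $\rho$ fixed by $\Gamma_j$, we have $\dim M^{\Gamma_j}-\rk O^{\Gamma_j}=\ind_{G_j}(\rho)$.
\item The restriction of $s$ to $M^{\Gamma_r}$ has injective derivative at each zero.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the quadratic form
\[
\widehat Q_A(x,y)=Q_A(x)+2\langle d_Ax,y\rangle\qquad\text{on }C^2\oplus C^3 .
\]
Let $A$ be flat, and let $R$ be the rank of $d_A\colon C^2\to C^3$. The orthogonal complement of $d_AC^2$ in $C^3$ lies in the radical. A complement of the cocycles in $C^2$, together with $d_AC^2$, spans a nondegenerate subspace of signature $(R,R)$. The form that remains after splitting off these two subspaces is isometric to $Q_A$ on the cocycles. So the positive and negative indices of $\widehat Q_A$ are
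\[
n_\pm=h^\pm+R,\qquad\text{where}\quad R=(c^0-c^1+c^2)-(h^0-h^1+h^2).
\]
By \eqref{eq:euler}, the sum $n_++n_-$ is locally constant on $\mathcal R$. Both terms are lower semicontinuous, so each is locally constant.

Since $\mathcal R$ is compact, there is therefore an $\epsilon>0$ such that, for flat $A$, all negative eigenvalues of $\widehat Q_A$ are less than $-4\epsilon$. Choose $\mathcal U$ so small that no $\widehat Q_A$ with $A\in\mathcal U$ has an eigenvalue in $[-3\epsilon,-\epsilon]$, that $F$ vanishes only on $\mathcal R$, and that Lemma \ref{lem:isotropic} holds on $\mathcal U$.

Let $\mathcal N_A$ be the sum of the eigenspaces with eigenvalue less than $-3\epsilon$. These spaces form a smooth equivariant vector bundle over $\mathcal U$. Let $O$ be the pullback to $M$ of its orthogonal complement in $C^2\oplus C^3$. Define $s(A,y)$ to be the orthogonal projection of $(F(A),y)$ to $O$.

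Suppose that $s(A,y)=0$, and write $F=F(A)$. Then $(F,y)\in\mathcal N_A$, so
\[
3\epsilon(|F|^2+|y|^2)\leq|\widehat Q_A(F,y)|\leq\epsilon|F|^2+2\epsilon|F||y|\leq2\epsilon(|F|^2+|y|^2).
\]
Hence $F=0$ and $y=0$, which proves (1).

At a zero of $s$,
\[
\dim M-\rk O=(c^1-c^0+\dim\g)+c^3-(c^2+c^3-n_-)=\dim\g-h^0+h^1-h^+ .
\]
Taking $\Gamma_j$-fixed points of $\mathcal A$, $C^*$, $\widehat Q$ and $\mathcal N$ gives the same construction for the group $G_j$. The same calculation then proves (2).

For (3), suppose that the derivative kills a tangent vector $(a,y)$ to $M^{\Gamma_r}$. Then $(d_Aa,y)\in\mathcal N_A$. But $\widehat Q_A(d_Aa,y)=0$, so $y=0$ and $d_Aa=0$. Thus $a$ is an untwisted cocycle that vanishes on the maximal tree. Since $H^1(D;\R)=0$, it is zero.
\end{proof}

\subsection{Counting modulo two}
Let $s$ be a section of a vector bundle whose rank equals the dimension of the base, and suppose that its zero set is compact. Write $\#s\in\Z_2$ for the number of zeros of a small transverse perturbation. It depends only on the restriction of $s$ to a neighborhood of the zero set. The next lemma is a standard form of Borsuk's theorem.

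\begin{lemma}\label{lem:borsuk}
Let $\iota$ be a smooth involution of such a bundle $E\to M$, and let $s$ be a smooth equivariant section with compact zero set. If $\dim M^\iota=\rk E^\iota$ at every fixed zero, then $\#s=\#(s|_{M^\iota})$.
\end{lemma}

\begin{proof}
After shrinking $M$, the equality of dimensions holds on all of $M^\iota$. Perturb $s$ equivariantly so that $s|_{M^\iota}$ is a transverse section of $E^\iota$. At each of the finitely many fixed zeros, the derivative is block diagonal with respect to the eigenspaces of $\iota$, and the block on the $(-1)$-eigenspaces is square. A small equivariant perturbation vanishing on $M^\iota$ makes that block invertible. The other zeros now form a compact subset of the region where $\iota$ acts freely. Make them transverse by a perturbation on the quotient. They then occur in pairs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extend}]
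Let $P$ be the product of the conjugacy classes of $X_1,\dots,X_m$. It is a closed connected manifold. Let $Z$ be the union of those components of $\mathcal R$ that contain an admissible diagonal representation $\rho$ with $(\rho(x_1),\dots,\rho(x_m))\in P$. As $\mathcal R$ is a compact real algebraic set, $Z$ is compact and open in $\mathcal R$, and its components are path connected. It is invariant because $G$ is connected.

Every $\rho\in Z$ is admissible and satisfies $\varphi(\rho):=(\rho(x_1),\dots,\rho(x_m))\in P$. We must show that $\varphi\colon Z\to P$ is onto.

By (i), $\rho(x_i')$ is conjugate to $\rho(x_i)^{-1}$ for every $\rho\in Z$. If $\rho$ takes values in $G_j$, these elements are even conjugate in $G_j$. Indeed, the first $j$ diagonal entries of $\rho$ are admissible characters, to which (i) applies, and the remaining blocks then have the same eigenvalues. So Lemma \ref{lem:index} gives
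\begin{equation}\label{eq:indexj}
\ind_{G_j}(\rho)=\sum_{i=1}^m\bigl(\dim\g_j-\dim\g_j^{L_i}\bigr).
\end{equation}
For $j=0$ this is $\dim P$.

Replace $M$ by a small invariant neighborhood of $Z$ on which $s$ has no other zeros and $\dim M-\rk O=\dim P$. Extend $\varphi$ to a smooth equivariant map $M\to P$ by taking the holonomy along edge loops representing the $x_i$ and projecting to the nearest point of $P$.

For $p\in P$, consider the mod $2$ intersection number of $(s,\varphi)$ with the product of the zero section and $\{p\}$. It is independent of $p$, because $Z$ is compact and $P$ is connected. It is zero if $p\notin\varphi(Z)$. So it suffices to show that it is nonzero at one point.

Take $p$ to be a tuple of diagonal matrices, and choose a $\Gamma_r$-equivariant chart centered at $p$. Then $(s,\varphi)$ becomes an equivariant section of $O\oplus T_pP$ near its compact zero set $Z\cap\varphi^{-1}(p)$. At a zero fixed by $\Gamma_j$, the right side of \eqref{eq:indexj} is $\dim(T_pP)^{\Gamma_j}$. By Proposition \ref{prop:model}(2), we may therefore apply Lemma \ref{lem:borsuk} successively to $\iota_1,\dots,\iota_r$. The intersection number is thus the mod $2$ count on $M^{\Gamma_r}$.

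There all zeros are nondegenerate, by Proposition \ref{prop:model}(3). They are precisely the admissible diagonal representations with $\varphi(\rho)=p$. By (ii), each diagonal entry of such a representation ranges over a coset of a subgroup of $\Hom(H_1(D),U(1))$. This group has odd order, so the number of zeros is odd.
\end{proof}

\section{Concordance of Montesinos knots and their mutants}\label{sec:knots}

\subsection{Crossing pairs}

\begin{proposition}\label{prop:crossing}
Let $K$ be a Montesinos knot with all $\alpha_i\geq3$ odd, and let $W$ be the double cover of $B^4$ branched over a locally flat slice disc for $K$. Suppose that $i<j<i'<j'$, where $\{i,i'\}$ and $\{j,j'\}$ are complementary pairs. Then the group
\[
\bigl\{\psi\in\X(W):\ \psi(f)=1\text{ and }\psi(x_t)=1\text{ for }t\notin\{i,j,i',j'\}\bigr\}
\]
is not equal to $\X_{ii'}\times\X_{jj'}$.
\end{proposition}

\begin{proof}
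Suppose that the two groups are equal. The manifold $W$ is a $\Z_2$-homology ball \cite[Lemma 2]{CG}. Glue to it the mapping cylinder of the Seifert fibration $Y\to S^2$. The result is a closed 4-orbifold with $b_2=1$. Let $D$ be the complement of open cone neighborhoods of its $n$ singular points.

The group $\pi_1(D)$ is the quotient of $\pi_1(W)$ by the normal closure of $f$, so it receives a homomorphism from $\Delta$. Moreover $H_1(D;\Z_2)=0$, and the intersection form of $D$ has rank one and is definite.

The $t$-th singular point has a neighborhood $(D^2\times D^2)/\Z_{\alpha_t}$, and $x_t$ generates the fundamental group of its boundary. For a complementary pair, the two generators rotate the base disc by the same angle and the fiber disc by opposite angles. Complex conjugation in the fiber therefore gives an orientation-reversing homeomorphism between the two lens spaces that matches the generators. We apply Theorem \ref{thm:extend} to the pairs $(x_i,x_{i'})$ and $(x_j,x_{j'})$. Its hypotheses (i) and (ii) follow from our supposition.

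Put $\zeta=e^{2\pi\sqrt{-1}/\alpha_i}$ and $\omega=e^{2\pi\sqrt{-1}/\alpha_j}$. Let $A=\operatorname{diag}(1,\zeta,\zeta^2)\in U(3)$, which has distinct eigenvalues. Let $B\in U(3)$ act by $\omega$ on the line $\ell$ spanned by $(1,1,1)$ and by the identity on $\ell^\perp$.

Theorem \ref{thm:extend} gives a representation $\rho$ with $\rho(x_i)=A^2$ and $\rho(x_j)=B^2$ that deforms to an admissible diagonal representation. In the notation of Lemma \ref{lem:lift}, we have $\rho(y_i)=A$ and $\rho(y_j)=B$. Put $A'=\rho(y_{i'})$ and $B'=\rho(y_{j'})$. Then $B'$ is conjugate to $B^{-1}$, and $\rho(y_t)=1$ for all other $t$.

The curve $\widetilde K$ bounds the lifted disc in $W$. By Lemma \ref{lem:lift}, the image of $y_1\cdots y_n$ has square $1$ throughout the deformation. At the diagonal end this image is $1$, so it is $1$ everywhere. Together with the relation $x_1\cdots x_n=1$, this gives
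\[
ABA'B'=1\qquad\text{and}\qquad A^2B^2A'^2B'^2=1 .
\]
Eliminating $B'$ gives $A^2B^2A'^2=(ABA')^2$, that is,
\[
(AB)(BA')=(BA')(AB).
\]
Hence the matrix $S=(BA')(AB)$ commutes with $AB$.

Now $S=BB''$, where $B''=A'AB$. This matrix is conjugate to $ABA'=B'^{-1}$, and so to $B$. Thus $B''$ acts by $\omega$ on some line $\ell''$ and by the identity on its orthogonal complement.

We claim that the image of $S-1$ is $\ell+\ell''$. If $\ell=\ell''$, this holds because $\omega^2\neq1$. If $\ell\neq\ell''$ and $Sv=v$, then $B''v-v=B^{-1}v-v$ lies in $\ell''\cap\ell=0$. So the fixed space of the unitary matrix $S$ is $(\ell+\ell'')^\perp$, and the claim follows.

It follows that $\ell+\ell''$ is invariant under $AB$. It is invariant under $B$ because it contains $\ell$. So it is invariant under $A$. But the smallest $A$-invariant subspace containing $(1,1,1)$ is $\C^3$, whereas $\dim(\ell+\ell'')\leq2$. This is a contradiction.
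\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implication (2)$\Rightarrow$(1) is clear, and (3)$\Rightarrow$(2) was proved in Section \ref{sec:pretzel}. We prove (1)$\Rightarrow$(3).

Let $n$ be odd, and suppose that $K=P(p_1,\dots,p_n)$ is slice. After taking the mirror image if necessary, $e(Y)>0$. Since $\sigma(K)=0$, equation \eqref{eq:signature} gives $k=l+1$. Let $W$ be the double cover of $B^4$ branched over a smooth slice disc. By Proposition \ref{prop:matching}, all but one of the parameters are matched in opposite pairs so that $\X(W)=\prod\X_{ii'}$.

Place the indices on a circle and join each matched pair by a chord. By Proposition \ref{prop:crossing}, no two chords cross. If there is any chord, consider the side of it that does not contain the unmatched index. An innermost chord on that side, possibly the original one, joins adjacent indices. Delete these two entries and repeat. This proves (3).

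Now let $n$ be even, and suppose that $P(p_1,\dots,p_n)$ is slice. Choose an odd integer $c$ larger than all $|p_i|$. The knot $P(p_1,\dots,p_n,c)$ is obtained by joining the two components of the link with one twisted band, so it is slice. By the previous case its parameters can be reduced to a single entry. The entry $c$ can never be deleted, so the same deletions reduce $(p_1,\dots,p_n)$ to the empty sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
Suppose that $K$ is topologically slice, and let $W$ be the branched double cover as above. Let $p$ be a prime dividing $\alpha_i$. It divides no multiplicity except $\alpha_i$ and $\alpha_{i'}$. The standard presentation of $H_1(Y)$ then shows that $H_1(Y;\Z_p)$ is one-dimensional, so the $p$-primary part of $H_1(Y)$ is cyclic.

The denominator of $e(Y)$ is prime to $\alpha_i$, because the pair $\{i,i'\}$ contributes an integer. So $\alpha_i^2$ divides $|H_1(Y)|$, and $\alpha_i$ divides $|\X(W)|$. By the cyclicity just shown, $\X(W)$ contains every character of order dividing $\alpha_i$. In particular it contains $\X_{ii'}$, and in the same way it contains $\X_{jj'}$.

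Conversely, a character of $\Delta$ that is trivial on the remaining generators satisfies $\psi(x_ix_{i'})\psi(x_jx_{j'})=1$. The two factors have coprime orders, so both equal $1$, and $\psi\in\X_{ii'}\times\X_{jj'}$. This contradicts Proposition \ref{prop:crossing}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
The branched double cover does not depend on the order of the parameters. Each ordering determines a matching of $2g$ points on a line, and all matchings arise equally often. If the matching has no crossing, the knot is ribbon by Theorem \ref{thm:main}. Otherwise it is not topologically slice, by Theorem \ref{thm:top}. There are $(2g)!/(2^gg!)$ matchings, and $(2g)!/(g!(g+1)!)$ of them have no crossing.
\end{proof}

When one parameter is even, the lift of the knot turns back at the corresponding cone point. The representations used above then kill it regardless of the order of the tangles, so a different relation would be needed. We close with this case and with the problem of orders, which Greene and Jabuka solved for three odd strands.

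\begin{question}
Which orderings of the parameter sets found by Lecuona in \cite{Lec15} give slice knots? Does every knot in Theorem \ref{thm:main} that is not ribbon have infinite order in the concordance group?
\end{question}

\end{document}
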